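# Hermitian–Yang–Mills metrics for arbitrary singular Kähler metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact normal Kähler variety. We prove the Donaldson–Uhlenbeck–Yau theorem, with its converse, uniqueness and an $L^2$ curvature bound, for every Kähler metric on $X_{\rm reg}$. More generally, we allow every closed positive $(1,1)$-current that is a Kähler metric on a Zariski open set. Nothing is assumed about its potentials, its volume form or its Sobolev constant. As a consequence we obtain the Kobayashi–Hitchin correspondence for all big classes. The method also removes all hypotheses on the base manifold from Simpson's existence theorem for analytically stable vector bundles.

## 1. Introduction

### 1.1. Known results

Ou [Ou, Theorems 1.5, 1.6] showed that a stable reflexive sheaf on a compact normal Kähler variety carries an admissible Hermitian–Yang–Mills (HYM) metric, assuming a conjectural uniform Sobolev inequality. This extends the theorems of Donaldson, Uhlenbeck–Yau [UY] and Bando–Siu [BS]. The best results known to me are the following.

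- **Kähler forms on $X$.** X. Chen [Ch] proved Ou's statement unconditionally and bounded the Yang–Mills energy by the discriminant of a resolution. Cao–Graf–Naumann–Păun–Peternell–Wu [C+] gave another proof, with estimates near the singular set. Uniform Sobolev inequalities were proved in [GPSS]. Pan [Pa] obtained a non-Kähler analogue.
- **Singular base metrics.** Jinnouchi [Ji] proved the correspondence for *adapted* currents in *nef and big* classes. Such a current has a polynomial lower bound, and is a limit of Kähler metrics whose volume densities are bounded in $L^q$ for some $q>1$. His results for big classes require a bimeromorphic Zariski decomposition. The Bogomolov–Gieseker inequality for big classes is in [IJZ].
- **Non-compact bases.** Simpson [Si] assumes finite volume, an exhaustion function with bounded Laplacian, and a global mean value inequality. Variants under other hypotheses on the base are in [Mo], [ZZZ] and [WZ].

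We show that no control on the singularities of the base metric is needed.

### 1.2. Setting

Let $X$ be an irreducible compact normal Kähler variety of dimension $n\ge2$, and $\mathcal F$ a torsion-free coherent sheaf of rank $r$. Let $M\subset X_{\rm reg}$ be a non-empty Zariski open set on which $\mathcal F$ is locally free.

A *model* is a modification $p:Y\to X$, with $Y$ a compact Kähler manifold, such that $E=p^*\mathcal F/\text{torsion}$ is locally free. By the theorems of Rossi and Hironaka, there is a model that is an isomorphism over $M$ and for which $D=Y\setminus M$ is a divisor. Fix such a model, a Kähler form $\eta$ on $Y$, and a smooth metric $H_0$ on $E$.

Let $\omega$ be **any** Kähler form on $M$ of finite mass, meaning
$$\int_M\omega\wedge\eta^{n-1}<\infty .$$
Equivalently, $\omega$ extends to a closed positive current on $Y$, and hence on every model. *This is automatic if $X\setminus M$ has codimension at least two* (Lemma 2.1).

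**Stability.** On every model, the extension by zero of $\omega^k$ is a closed current. Denote its cohomology class by $\langle\omega^k\rangle$. A non-zero saturated subsheaf $\mathcal S\subset\mathcal F$ generically coincides with a subbundle $S\subset E$ on a suitable model. Put
$$\mu(\mathcal S)=c_1(S)\cdot\langle\omega^{n-1}\rangle/\operatorname{rk}S .$$
This number is unchanged by pull-back, so it does not depend on the model.

We call $\mathcal S$ *stable* if $\mu(\mathcal S')<\mu(\mathcal S)$ for all saturated $0\ne\mathcal S'\subsetneq\mathcal S$, and *semistable* if $\le$ holds. We call $\mathcal F$ *polystable* if it is generically the direct sum of stable saturated subsheaves of slope $\mu(\mathcal F)$. For reflexive $\mathcal F$ and a Kähler form on $X$, these are the usual notions.

**Growth.** Write $dV=\omega^n/n!$. A function $u\ge0$ on $M$ is *tame* if, for all large $t$, there are smooth functions $\chi_t:M\to[0,1]$ such that
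$$u\le t\ \text{ on }\{\chi_t>0\},\qquad \chi_t\to1\ \text{pointwise},\qquad t\int_M|\partial\chi_t|^2dV\to0 .$$
Informally, $\{u>t\}$ has capacity $o(1/t)$. Bounded functions are tame. So are sums of tame functions (multiply the cut-offs) and functions dominated by tame ones.

A smooth metric $H=H_0e^s$ on $\mathcal F|_M$ is *tame* if $|s|$ is tame. This does not depend on the model or on $H_0$. The metric is *HYM* if $K_H:=i\Lambda_\omega F_H$ is a constant multiple of the identity.

### 1.3. Results

Put $\operatorname{disc}(E)=2rc_2(E)-(r-1)c_1(E)^2$. A superscript $\circ$ denotes the trace-free part.

**Theorem A.** *Let $\omega$ be any Kähler form of finite mass on $M$.*

1. *$\mathcal F|_M$ has a tame HYM metric if and only if $\mathcal F$ is polystable.*
2. *All tame HYM metrics have the same Chern connection. If $\mathcal F$ is stable, they are constant multiples of one another.*
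3. *Every tame HYM metric $H$ is admissible, that is, $F_H\in L^2(M,\omega)$. On every model,*
$$\int_M|F_H^\circ|_H^2\,dV\le\frac{4\pi^2}{r\,(n-2)!}\operatorname{disc}(E)\cdot\langle\omega^{n-2}\rangle .$$
*In particular, $H$ is projectively flat if the right side vanishes.*
4. *If $\mathcal F$ is semistable, then $\operatorname{disc}(E)\cdot\langle\omega^{n-2}\rangle\ge0$ on every model.*

For a Kähler form on $X$, this contains Ou's existence theorem. It also applies to singular Kähler–Einstein metrics on log canonical varieties, and to complete metrics on $X_{\rm reg}\neq X$. For the latter the Sobolev inequality is false: it would bound the volumes of unit balls from below, whereas the total volume is finite. Since tensor products of tame HYM metrics are tame and HYM, polystability is preserved by tensor products modulo torsion.

Let $\sigma_D$ be the canonical section of $\mathcal O(D)$, with a smooth norm. We say that $H$ has *polynomial growth* if $C^{-1}|\sigma_D|^{N}H_0\le H\le C|\sigma_D|^{-N}H_0$ for some $C,N$.

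**Theorem B.** *Let $X$ be a compact Kähler manifold and $\alpha$ any big class, with ample locus $\operatorname{Amp}(\alpha)$.*

1. *The class $\alpha$ contains a positive current with minimal singularities that is a Kähler form $\omega$ on $\operatorname{Amp}(\alpha)$ and whose volume density is in $L^q(X)$ for some $q>1$.*
2. *Fix any such current, and let $M\subset\operatorname{Amp}(\alpha)$ be the locus where $\mathcal F$ is locally free. Then $\mathcal F$ is polystable for the slope $c_1(\cdot)\cdot\langle\alpha^{n-1}\rangle/\operatorname{rk}$ if and only if $\mathcal F|_M$ has a HYM metric of polynomial growth. This metric is admissible and its connection is unique.*
3. *A polystable vector bundle with $\operatorname{disc}(\mathcal F)\cdot\langle\alpha^{n-2}\rangle=0$ is projectively flat on $\operatorname{Amp}(\alpha)$.*

This removes the nefness and Zariski decomposition hypotheses of [Ji]. Theorem B uses Tosatti's recent orthogonality theorem [To2]. Theorems A and C do not.

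**Theorem C.** *Let $(M,\omega)$ be any connected Kähler manifold, and $(E,H_0)$ a Hermitian holomorphic vector bundle with $K_{H_0}^\circ\in L^1$. Assume that it is analytically stable:*
$$\int_M\big(\operatorname{tr}(\Pi K^\circ_{H_0})-|\bar\partial\Pi|^2\big)dV<0$$
*for the orthogonal projection $\Pi$ onto every proper non-zero saturated subsheaf. Then there is a metric $H=H_0e^s$ with $K_H^\circ=0$, $\det H=\det H_0$ and $|s|$ tame.*

Simpson's hypotheses give a bounded $s$, whereas we obtain a tame one. In Theorem A, "tame" cannot be replaced by "bounded" or by "of polynomial growth" (Remark 2.4).

### 1.4. Method and quoted results

We use the blow-up argument of Uhlenbeck–Yau and Simpson, and exhaustion by Dirichlet problems as in [Mo, ZZZ]. There are three further ingredients.

- We test the equation only against *bounded* functions of $s$. This idea is borrowed from the theory of scalar elliptic equations with $L^1$ data (Boccardo–Gallouët). It lets us normalise on one fixed ball, so no global estimate is needed.
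- A comparison of masses extends the destabilising subsheaf across $D$, however degenerate $\omega$ is.
- We approximate $\omega$ from above by complete metrics, for which the Chern–Weil formula is exact.

We write $dd^c=i\partial\bar\partial$, $\Delta=\Lambda_\omega dd^c$ and $F_0=F_{H_0}$. Norms refer to $H_0$ unless indicated otherwise. For a smooth closed form $\theta$, let $V_\theta$ be the largest non-positive $\theta$-psh function. Fix a smooth $\zeta:\mathbb R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$.

A *weak subbundle* is a section $\Pi\in W^{1,2}_{\rm loc}(\operatorname{End}E)$ with $\Pi=\Pi^*=\Pi^2$ and $(1-\Pi)\bar\partial\Pi=0$. We use the following known results.

**(Q1)** (Skoda–El Mir; [BEGZ, Proposition 1.6, Theorem 1.8].) If $\omega$ has finite mass, then $\int_M(\omega+\eta)^n<\infty$, and each $\omega^k$ extends by zero to a closed current.

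**(Q2)** ([UY, §7]; see also [Si, §5].) A weak subbundle is almost everywhere the projection onto a saturated coherent subsheaf. This statement is local.

**(Q3)** ([Do] for $\varepsilon=0$; [ZZZ, Theorem 5.1].) On a compact connected Kähler manifold with non-empty smooth boundary, and for constants $\lambda\in\mathbb R$ and $\varepsilon\ge0$, the equation $K_{H_0e^s}-\lambda+\varepsilon s=0$ has a smooth solution with $s=0$ on the boundary.

**(Q4)** ([BS, Proposition 1] and linear elliptic theory.) Suppose that Kähler forms $\omega_j$ converge to $\omega$ in $C^\infty_{\rm loc}$, and that $s_j$ and $\Lambda_{\omega_j}F_{H_0e^{s_j}}$ are locally uniformly bounded. Then $s_j$ is bounded in $W^{2,q}_{\rm loc}$ for every $q<\infty$.

**(Q5)** ([DDL, Lemma 4.3].) Let $\varphi$ be a $\theta$-psh function of positive non-pluripolar mass on a compact Kähler manifold, so that $[\theta]$ is big. Then $h+(b-1)V_\theta\le b\varphi$ for some $b>1$ and some $\theta$-psh function $h$.

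The theorems are classical when $M$ is compact, so we assume that it is not.

## 2. Potential theory on $M$

**Lemma 2.1.** *If $X\setminus M$ has codimension at least two, every Kähler form on $M$ has finite mass.*

*Proof.* Each point of $X$ has a neighbourhood $U$ with a finite surjective map $f$ to a ball in $\mathbb C^n$. The set $\Sigma=f(U\setminus M)$ is analytic of codimension at least two. So the closed positive current $f_*\omega$ extends across $\Sigma$ [Ha], and it equals $dd^cv$ with $v$ psh.

Away from $\Sigma$ and the branch locus, $f_*\omega$ is a sum over the sheets of $f$. Thus $\omega\le dd^c(v\circ f\circ p)$ on a dense Zariski open subset of $p^{-1}(U)$. The right side has locally finite mass on $p^{-1}(U)$. ∎

For an effective divisor $Z$ on a model, put $\rho_Z=-\log|\sigma_Z|^2$, with a smooth norm scaled so that $\rho_Z\ge1$. Off $Z$ we have $dd^c\rho_Z=\vartheta_Z$, where $\vartheta_Z$ is a smooth form in $2\pi c_1(Z)$.

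Write $\rho=\rho_D$ and choose $A>0$ with $\pm\vartheta_D\le A\eta$. Define
$$\xi=(A+1)\eta-dd^c\log\rho\ \ge\ \eta+\rho^{-2}\,i\partial\rho\wedge\bar\partial\rho .$$
The function $-\log\rho$ is bounded above, so it extends to an $(A+1)\eta$-psh function on $Y$. Hence $\xi$ has finite mass, and (Q1) gives
$$\int_M(\omega+\xi)^n<\infty. \tag{2.1}$$
The functions $\zeta_k=\zeta(\rho/k)$ have compact support in $M$. With $C$ independent of $k$, they satisfy
$$i\partial\zeta_k\wedge\bar\partial\zeta_k\le C\,1_{\{\rho\ge k/2\}}\,\xi,\qquad \pm dd^c\zeta_k\le C\,1_{\{\rho\ge k/2\}}\,\xi. \tag{2.2}$$
In particular $\int_M|\partial\zeta_k|^2dV\to0$.

**Lemma 2.2.** *Let $v\in W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$ be real, with $|v|$ tame. Suppose $\Delta v\ge-g$, where $g\ge0$ is continuous and integrable. Then $\Delta v\,dV$ is a finite signed measure of total mass zero.*

*Proof.* Multiplying $\chi_t$ by $\zeta_{k(t)}$, with $k(t)\to\infty$ fast enough, we may assume that $\chi_t$ has compact support. Put $a_t=\|\partial\chi_t\|_2=o(t^{-1/2})$ and $b_t=\|\chi_t\partial v\|_2$.

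Test the inequality against $\chi_t^2(v+t)$, which lies between $0$ and $2t\chi_t^2$. This gives
$$b_t^2\le2t\|g\|_1+4ta_tb_t,$$
so $b_t=O(t^{1/2})$. Therefore $|\int\chi_t^2\Delta v\,dV|\le2a_tb_t\to0$. Fatou's lemma shows that the positive measure $(\Delta v+g)dV$ is finite. Dominated convergence finishes the proof. ∎

**Lemma 2.3.** *Let $Z$ be an effective divisor on a model that is an isomorphism over a non-empty Zariski open set $M'\subset M$.*

(a) *$Z\cdot\langle\omega^{n-1}\rangle\ge\int_{Z\cap M'}\omega^{n-1}\ge0$.*

(b) *If $Z\cdot\langle\omega^{n-1}\rangle=0$, then $\rho_Z$ is tame on $M'$.*

*Proof.* (a) The smooth forms
$$\frac{|\sigma_Z|^2}{|\sigma_Z|^2+\varepsilon}\,\vartheta_Z+dd^c\log(|\sigma_Z|^2+\varepsilon)$$
are semipositive and converge weakly to $2\pi[Z]$ as $\varepsilon\to0$. By (Q1), their integrals against $\omega^{n-1}$ over $M'$ converge to $2\pi Z\cdot\langle\omega^{n-1}\rangle$. Now use lower semicontinuity of mass on $M'$.

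(b) Take $\chi_t=\zeta(\rho_Z/t)$. Let $\beta''=(\zeta')^2$, with $\beta=0$ on $[1,\infty)$. The function $t\beta(\rho_Z/t)$ is smooth on the model, and its $dd^c$ equals $t\,i\partial\chi_t\wedge\bar\partial\chi_t+\beta'(\rho_Z/t)\vartheta_Z$. By (Q1),
$$t\int i\partial\chi_t\wedge\bar\partial\chi_t\wedge\omega^{n-1}=-\int\beta'(\rho_Z/t)\,\vartheta_Z\wedge\omega^{n-1}.$$
The right side tends to $-2\pi\beta'(0)\,Z\cdot\langle\omega^{n-1}\rangle=0$. ∎

**Remark 2.4.** On $M$, the bundle $\mathcal O(D)$ has the flat metric for which $\sigma_D$ has length one. It has polynomial growth and is unbounded relative to a smooth metric. If $D\cdot\langle\omega^{n-1}\rangle=0$, it is the tame HYM metric. If $D\cdot\langle\omega^{n-1}\rangle>0$, it gives a flat metric of polynomial growth on the unstable bundle $\mathcal O\oplus\mathcal O(D)$.

## 3. Extension of subbundles of finite energy

**Lemma 3.1.** *There is $c>0$ with the following property. Let $N\to M$ be a proper modification with $N$ smooth, and let $\Omega$ be a smooth closed positive $(n-1,n-1)$-form on $N$. Then*
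$$c\int_N\Omega\wedge\eta\le\int_N\Omega\wedge\omega .$$

*Proof.* Write the extension of $\omega$ to $Y$ as $\theta+dd^c\varphi$. Its non-pluripolar mass is $\int_M\omega^n>0$. Take $b,h$ as in (Q5), and a potential $\psi_0\le V_\theta$ of a Kähler current in $[\theta]$. Following [DX], put $\psi=(h+(b-1)\psi_0)/b$. Then $\psi\le\varphi$, and $\theta+dd^c\psi\ge2c\eta$ for some $c>0$.

On $M$, the function $w=\psi-\varphi-(c/A)\rho$ satisfies
$$\omega+dd^cw\ge c\eta,\qquad w\le-(c/A)\rho .$$
Let $g$ be smooth and convex, with $g=0$ on $(-\infty,0]$ and $g'=1$ on $[1,\infty)$. Pull everything back to $N$. The function $g(w+k)$ is bounded and has compact support. Moreover
$$\omega+dd^cg(w+k)\ge c\,g'(w+k)\,\eta .$$
Indeed, for smooth $w$ the left side is at least $(1-g')\omega+g'(\omega+dd^cw)$. The general case follows by locally approximating $w$ from above by smooth $(\omega-c\eta)$-psh functions.

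Since $\Omega$ is closed, $\int_N\Omega\wedge dd^cg(w+k)=0$. Hence $c\int g'(w+k)\,\Omega\wedge\eta\le\int\Omega\wedge\omega$. Let $k\to\infty$. ∎

Put $\lambda=2\pi n\,\mu(\mathcal F)/\int_M\omega^n$ and $P=K_{H_0}-\lambda$. By (Q1), $P\in L^1$ and $\int\operatorname{tr}P\,dV=0$. For a weak subbundle on $M$, define
$$d(\Pi)=\int_M\big(\operatorname{tr}(\Pi P)-|\bar\partial\Pi|^2\big)dV. \tag{3.1}$$
If $\Pi$ projects onto a holomorphic subbundle $S$, the Gauss–Codazzi formula reads
$$i\operatorname{tr}F_{S}=\operatorname{tr}(\Pi\, iF_0)-\beta_\Pi,\qquad \beta_\Pi=i\operatorname{tr}(\partial_{H_0}\Pi\wedge\bar\partial\Pi)\ge0, \tag{3.2}$$
and $\Lambda\beta_\Pi=|\bar\partial\Pi|^2$. Given a saturated $\mathcal S\subset\mathcal F$, apply this on a model where it is a subbundle. We find that its projection $\Pi_{\mathcal S}$ satisfies $\bar\partial\Pi_{\mathcal S}\in L^2$ and
$$d(\Pi_{\mathcal S})=\frac{2\pi\operatorname{rk}\mathcal S}{(n-1)!}\big(\mu(\mathcal S)-\mu(\mathcal F)\big). \tag{3.3}$$

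**Proposition 3.2.** *Every weak subbundle $\Pi$ on $M$ with $\bar\partial\Pi\in L^2(M,\omega)$ equals $\Pi_{\mathcal S}$ for a saturated coherent subsheaf $\mathcal S\subset\mathcal F$.*

*Proof.* By (Q2), $\Pi$ defines a coherent subsheaf on $M$. Resolving its graph in the Grassmann bundle gives a proper modification $N\to M$ on which it is a subbundle $S$.

Choose $C$ so that $\pm\operatorname{tr}(\Pi\,iF_0)\le C\eta$. The form $\Theta=C\eta-i\operatorname{tr}F_S$ is smooth and closed on $N$, and $\beta_\Pi\le\Theta\le\beta_\Pi+2C\eta$. Hence $\int\Theta\wedge\omega^{n-1}<\infty$. Applying Lemma 3.1 to the forms $\Theta\wedge\omega^k\wedge\eta^{n-2-k}$, for $0\le k\le n-2$, gives
$$c^{n-1}\int_M\beta_\Pi\wedge\eta^{n-1}\le\int_N\Theta\wedge\omega^{n-1}<\infty .$$
Together with (2.2), this shows that $\zeta_k\Pi$ is bounded in $W^{1,2}(Y,\eta)$. So $\Pi$ is a weak subbundle on all of $Y$. By (Q2) it defines a saturated subsheaf $S_Y\subset E$. Take $\mathcal S=\ker(\mathcal F\to p_*(E/S_Y))$. ∎

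## 4. A compactness theorem

In this section $(M,\omega)$ is any connected Kähler manifold, and $(E,H_0)$ is any Hermitian holomorphic bundle of rank $r$ on it.

### 4.1. A pointwise identity

Let $H=H_0e^s$. At a point, choose an orthonormal eigenbasis of $s$, with eigenvalues $x_a$. Let $A_{ab}$ be the entry of $\bar\partial s$ in row $a$ and column $b$. For a smooth function $\phi:\mathbb R\to\mathbb R$ with primitive $\Phi$, put
$$\phi[x,y]=\frac{\phi(x)-\phi(y)}{x-y},\qquad Q_\phi(s)=\sum_{a,b}\phi[x_a,x_b]\,\frac{e^{x_a-x_b}-1}{x_a-x_b}\,|A_{ab}|^2 .$$
The quotients are extended continuously to the diagonal.

The entries of $\bar\partial(\phi(s))$ are $\phi[x_a,x_b]A_{ab}$. The $(b,a)$ entry of $\gamma=e^{-s}\partial_{H_0}e^s$ is $\frac{e^{x_a-x_b}-1}{x_a-x_b}\overline{A_{ab}}$. In particular $\operatorname{tr}(\phi(s)\gamma)=\partial\operatorname{tr}\Phi(s)$. Applying $i\Lambda\bar\partial$ and using $F_H=F_0+\bar\partial\gamma$, we get
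$$\Delta\operatorname{tr}\Phi(s)=Q_\phi(s)-\operatorname{tr}\big(\phi(s)(K_H-K_{H_0})\big). \tag{4.1}$$
If $\phi'\ge0$, every term of $Q_\phi$ is non-negative, so
$$Q_\phi(s)\ge\sum_a\phi'(x_a)|A_{aa}|^2. \tag{4.2}$$
The choice $\Phi(x)=(1+x^2)^{1/2}$ gives
$$\Delta\operatorname{tr}(1+s^2)^{1/2}\ge-\sqrt r\,|K_H-K_{H_0}|. \tag{4.3}$$

### 4.2. Sequences of metrics

A *test function* is a smooth bounded $\phi:\mathbb R\to\mathbb R$ with $\phi(0)=0$ and $\phi'>0$.

Suppose we are given Kähler forms $\omega_j\to\omega$ and real functions $\lambda_j\to\lambda$, both converging in $C^\infty_{\rm loc}(M)$. Let $H_j=H_0e^{s_j}$ be smooth metrics on increasing open sets $U_j$ with union $M$. Put
$$P=K_{H_0}-\lambda,\qquad P_j=i\Lambda_{\omega_j}F_0-\lambda_j,\qquad e_j=i\Lambda_{\omega_j}F_{H_j}-\lambda_j ,$$
and define $d$ by (3.1). We make two assumptions.

**(H1)** $P\in L^1$, $\int\operatorname{tr}P\,dV=0$, and $\int_M|P_j\,dV_j-P\,dV|\to0$.

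**(H2)** The integrals $\int_{U_j}|e_j|dV_j$ are bounded, and for every test function $\phi$,
$$\int_{U_j}Q_\phi(s_j)\,dV_j=\int_{U_j}\operatorname{tr}\big(\phi(s_j)(e_j-P_j)\big)dV_j .$$

Here $Q_\phi(s_j)$ is computed with $\omega_j$. These assumptions imply
$$\int_{U_j}Q_\phi(s_j)\,dV_j\le C\sup|\phi|, \tag{4.4}$$
with $C$ independent of $j$ and $\phi$.

**Lemma 4.1.** *Suppose that $\ell_j\to\infty$ and that $\sigma_j=s_j/\ell_j$ is locally uniformly bounded. Fix a test function $\phi$. Along a subsequence, $\sigma_j$ converges almost everywhere to a section $\sigma$ with constant eigenvalues. Let $\nu_1<\dots<\nu_k$ be the distinct ones, and let $\Pi_l$ be the projection onto the eigenspaces with eigenvalue at most $\nu_l$. Then $\Pi_l$ is a weak subbundle, $\bar\partial\Pi_l\in L^2$, and*
$$\sum_{l<k}\big(\phi(\nu_{l+1})-\phi(\nu_l)\big)\,d(\Pi_l)\ \ge\ \limsup_j\Big(-\int_{U_j}\operatorname{tr}(\phi(\sigma_j)e_j)\,dV_j\Big).$$

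*Proof.* Put $q_m(x,y)=\phi[x,y]\int_0^me^{t(x-y)}dt$. These functions are positive, continuous and increasing in $m$. Their limit $q_\infty(x,y)$ is $+\infty$ for $x\ge y$, and is $(\phi(y)-\phi(x))/(y-x)^2$ for $x<y$.

For a self-adjoint section $\tau$ with eigenvalues $y_a$, write $R_m(\tau)=\sum q_m(y_a,y_b)|(\bar\partial\tau)_{ab}|^2$. For the test function $\phi_j=\phi(\cdot/\ell_j)$ we have
$$Q_{\phi_j}(s_j)=R_{\ell_j}(\sigma_j)\ge R_m(\sigma_j)\qquad\text{when }\ell_j\ge m.$$
By (4.4), $\sigma_j$ is therefore bounded in $W^{1,2}_{\rm loc}$. A subsequence converges to some $\sigma$, weakly in $W^{1,2}_{\rm loc}$ and almost everywhere.

The operator that multiplies the $(a,b)$ entry by $q_m(y_a,y_b)^{1/2}$ depends continuously on $\tau$. So the operators attached to $\sigma_j$ converge almost everywhere and locally boundedly. Their values on $\bar\partial\sigma_j$ then converge weakly in $L^2_{\rm loc}$. Lower semicontinuity on compact sets, followed by monotone convergence, gives
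$$\int_MR_\infty(\sigma)\,dV\le\liminf_j\int_{U_j}Q_{\phi_j}(s_j)\,dV_j<\infty. \tag{4.5}$$

Thus $(\bar\partial\sigma)_{ab}=0$ almost everywhere whenever $y_a\ge y_b$. In particular the real functions $\operatorname{tr}\sigma^m$ are holomorphic, so the eigenvalues of $\sigma$ are constant.

Each $\Pi_l$ is a polynomial in $\sigma$. Hence $(\bar\partial\Pi_l)_{ab}=(\bar\partial\sigma)_{ab}/(y_a-y_b)$ if $y_a\le\nu_l<y_b$, and all other entries vanish. So $(1-\Pi_l)\bar\partial\Pi_l=0$. With $c_l=\phi(\nu_{l+1})-\phi(\nu_l)>0$, we also get
$$R_\infty(\sigma)=\sum_{l<k}c_l|\bar\partial\Pi_l|^2,\qquad \phi(\sigma)=\phi(\nu_k)-\sum_{l<k}c_l\Pi_l .$$
Since $\phi$ is bounded, (H1) and dominated convergence give
$$\int_{U_j}\operatorname{tr}(\phi(\sigma_j)P_j)\,dV_j\to-\sum_{l<k} c_l\int_M\operatorname{tr}(\Pi_lP)\,dV .$$
Insert these formulas and (H2) into (4.5). ∎

**Proposition 4.2.** *Assume (H1), (H2) and the following conditions:*

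- *$d(\Pi)<0$ for every weak subbundle $\Pi\ne0,1$ with $\bar\partial\Pi\in L^2$;*
- *$e_j\to0$ locally uniformly, and $\int_{U_j}|e_j|dV_j\to0$;*
- *$\int_B\operatorname{tr}s_j\,dV=0$ for a fixed ball $B\Subset U_1$.*

*Then a subsequence of $H_j$ converges, in $C^1_{\rm loc}$ and weakly in $W^{2,2}_{\rm loc}$, to a smooth metric $H=H_0e^s$ with $K_H=\lambda$ and $|s|$ tame.*

*Proof.* **Step 1: one ball controls every compact set.** Put $\ell_j=1+\int_B|s_j|dV$ and $g_j=\operatorname{tr}(1+s_j^2)^{1/8}$. The function $\phi(x)=\int_0^x(1+y^2)^{-3/4}dy$ is a test function, and (4.2) gives $|\bar\partial g_j|^2\le rQ_\phi(s_j)$. By (4.4), the Dirichlet integrals of $g_j$ are bounded.

Put $u_j=\operatorname{tr}(1+s_j^2)^{1/2}$, which is comparable to $g_j^4$ and to $1+|s_j|$. On any connected smooth domain $U$ with $B\subset U\Subset M$, the Poincaré inequality gives, for large $j$,
$$\int_Uu_j^{1/2}dV\le C_U\Big(1+\int_Bg_j^2\,dV\Big)\le C'_U\,\ell_j^{1/2}.$$
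By (4.3), $\Delta_{\omega_j}u_j\ge-C_U''$ on $U$. The local maximum principle with exponent $1/2$ [GT, Theorem 9.20] now yields $\sup_L|s_j|\le C_L\ell_j$ for every compact $L\subset M$.

**Step 2: $\ell_j$ is bounded.** Otherwise, apply Lemma 4.1 to a subsequence with $\ell_j\to\infty$. The limit satisfies $\int_B|\sigma|\,dV=1$ and $\int_B\operatorname{tr}\sigma\,dV=0$, so it has at least two distinct eigenvalues. The left side of the inequality in Lemma 4.1 is then negative, while the right side is zero. This is a contradiction.

So $s_j$ is locally uniformly bounded, and (Q4) gives the stated convergence. The limit solves $K_H=\lambda$ and is smooth by elliptic regularity.

**Step 3: tameness.** Let $\phi_t(x)=\arctan(x/t)$. Fatou's lemma, (H1) and (H2) give
$$\int_MQ_{\phi_t}(s)\,dV\le\int_M|P|\,|\phi_t(s)|\,dV .$$
The right side tends to $0$ as $t\to\infty$, because $P\in L^1$.

Put $\chi_t=\det\zeta(\sqrt r\,s/t)$. Then $\chi_t\to1$ pointwise, and $|s|\le t$ where $\chi_t>0$. Since $\phi_t'\ge1/(2t)$ on $[-t,t]$, (4.2) gives
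$$t\,|\bar\partial\chi_t|^2\le \frac Ct\sum_{|x_a|\le t}|A_{aa}|^2\le 2C\,Q_{\phi_t}(s).$$
Hence $|s|$ is tame. ∎

**Proof of Theorem C.** Take $\omega_j=\omega$ and $\lambda_j=\lambda=\frac1r\operatorname{tr}K_{H_0}$, so that (H1) holds. Exhaust $M$ by smooth domains $U_j\Subset M$. On $U_j$, solve (Q3) with both constants zero, and rescale the solution by a function so that $\det H_j=\det H_0$.

Then $e_j=0$, $\operatorname{tr}s_j=0$, and $s_j=0$ on $\partial U_j$. Since $\phi(0)=0$, the differential of $\operatorname{tr}\Phi(s_j)$ vanishes along $\partial U_j$. So integrating (4.1) gives (H2). By (Q2) and analytic stability, Proposition 4.2 applies. ∎

## 5. Proof of Theorem A

We return to the setting of §1.2. For $0<\delta\le1$, put $\omega_\delta=\omega+\delta\xi$. This is again a Kähler form of finite mass. Define the constant $\lambda_\delta$ and the section $P_\delta=i\Lambda_{\omega_\delta}F_0-\lambda_\delta$ by the condition $\int\operatorname{tr}P_\delta\,dV_\delta=0$.

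Since $\omega_\delta\ge\delta\eta$, both $P_\delta$ and $|F_0|_{\omega_\delta}$ are bounded for fixed $\delta$. By (2.1) and dominated convergence, as $\delta\to0$ we have $\lambda_\delta\to\lambda$ and
$$\kappa_\delta:=\int_M|P_\delta\,dV_\delta-P\,dV|\to0. \tag{5.1}$$

### 5.1. Approximate solutions

**Lemma 5.1.** *Suppose that $\mathcal F$ is semistable. There are metrics $H_\delta=H_0e^{s_\delta}$ on $M$ with the following properties, where $e_\delta=i\Lambda_{\omega_\delta}F_{H_\delta}-\lambda_\delta$.*

(a) *For each $\delta$, the sections $s_\delta$ and $e_\delta$ are bounded, $\bar\partial s_\delta\in L^2(\omega_\delta)$, and $|e_\delta|=|e_\delta|_{H_\delta}$.*

(b) *The identity in (H2) holds on $(M,\omega_\delta)$ for every constant multiple of $H_\delta$.*

(c) *As $\delta\to0$, we have $\int|e_\delta|^2dV_\delta\to0$, and $e_\delta\to0$ locally uniformly.*

*Proof.* Fix $\delta$ and $\varepsilon>0$. Use (Q3) to solve
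$$e:=i\Lambda_{\omega_\delta}F_{H_0e^s}-\lambda_\delta=-\varepsilon s$$
on each domain of an exhaustion of $M$. Formula (4.1) with $\phi(x)=x$ gives
$$\tfrac12\Delta_{\omega_\delta}|e|^2\ge\varepsilon\big(|e|^2-|e||P_\delta|\big)\ge-\tfrac\varepsilon4|P_\delta|^2. \tag{5.2}$$
By the maximum principle, $|e|\le C_\delta:=\sup|P_\delta|$. Using (Q4), we obtain in the limit a smooth solution $s_{\delta,\varepsilon}$ on $M$ with $\varepsilon|s_{\delta,\varepsilon}|\le C_\delta$.

Let $s$ be $s_{\delta,\varepsilon}$ plus a constant, and let $\phi'\geq0$. Then $\operatorname{tr}\Phi(s)$ is bounded, and by (4.1) its Laplacian is bounded below. Lemma 2.2 for $\omega_\delta$ shows that $Q_\phi(s)$ is integrable and gives the identity in (H2). This proves (a) and (b) for every choice of $\varepsilon$.

We now choose $\varepsilon$. Let $d_\delta$ be the quantity (3.1) for $\omega_\delta$. Since $\omega_\delta\ge\omega$, we have $\beta_\Pi\wedge\omega_\delta^{n-1}\ge\beta_\Pi\wedge\omega^{n-1}$. Hence Proposition 3.2, (3.3) and semistability give
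$$d_\delta(\Pi)\le d(\Pi)+\sqrt r\,\kappa_\delta\le\sqrt r\,\kappa_\delta$$
for every weak subbundle with $\bar\partial\Pi\in L^2(\omega_\delta)$.

Keep $\delta$ fixed and let $\varepsilon_j\to0$. Apply Lemma 4.1 on $(M,\omega_\delta)$ with $\ell_j=1/\varepsilon_j$, so that $\sigma_j=-e_j$. Use a test function equal to $x$ on $[-C_\delta,C_\delta]$. The limit $\sigma$ has constant norm. With $v_\delta=\int_MdV_\delta$, we get
$$\lim_j\int|e_j|^2dV_\delta=|\sigma|^2v_\delta\le(\nu_k-\nu_1)\sqrt r\,\kappa_\delta\le2\sqrt r\,\kappa_\delta|\sigma| .$$
So we can choose $\varepsilon\le\delta$ such that $s_\delta:=s_{\delta,\varepsilon}$ satisfies
$$\int|e_\delta|^2dV_\delta\le4r\kappa_\delta^2/v_\delta+\delta .$$
This tends to zero, by (5.1) and because $v_\delta\ge\int_MdV$. Locally uniform convergence follows from (5.2) and the local maximum principle. ∎

**Lemma 5.2.** *Work on $(M,\omega_\delta)$. Let $H=H_0e^s$, with $s$ and $K_H$ bounded and $\bar\partial s\in L^2$. Then*
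$$\int|F_H|_H^2\,dV_\delta=\int|K_H|_H^2\,dV_\delta+\int\operatorname{tr}(F_0\wedge F_0)\wedge\frac{\omega_\delta^{n-2}}{(n-2)!}.$$
*The same identity holds with $F_H^\circ$, $K_H^\circ$ and $F_0^\circ$.*

*Proof.* Let $F_t$ and $\partial_t$ belong to the metric $H_0e^{ts}$. Then $\dot F_t=\bar\partial\partial_ts$, and so
$$\tfrac d{dt}\operatorname{tr}F_t^2=2\bar\partial\partial\operatorname{tr}(sF_t),\qquad \tfrac d{dt}\operatorname{tr}(sF_t)=\tfrac12\bar\partial\partial\operatorname{tr}s^2-\operatorname{tr}(\bar\partial s\wedge\partial_ts).$$
This gives the Bott–Chern formula $\operatorname{tr}F_H^2-\operatorname{tr}F_0^2=2\bar\partial\partial R$, where
$$R=\operatorname{tr}(sF_0)-\int_0^1(1-t)\operatorname{tr}(\bar\partial s\wedge\partial_ts)\,dt .$$
The form $\partial_ts$ is the adjoint of $\bar\partial s$ for $H_0e^{ts}$. Hence $|R|\le C(1+|\bar\partial s|^2)$, which is integrable. By (2.2) and $\xi\le\omega_\delta/\delta$,
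$$\int\zeta_k(\operatorname{tr}F_H^2-\operatorname{tr}F_0^2)\wedge\omega_\delta^{n-2}=2\int\bar\partial\partial\zeta_k\wedge R\wedge\omega_\delta^{n-2}\to0 .$$
Pointwise, $\operatorname{tr}F_H^2\wedge\omega_\delta^{n-2}/(n-2)!=(|F_H|_H^2-|K_H|_H^2)dV_\delta$. Fatou's lemma gives $F_H\in L^2$, and dominated convergence gives the identity. For the trace-free version, subtract $1/r$ times the identity for $\det E$. ∎

By (2.1), as $\delta\to0$,
$$\int\operatorname{tr}(F_0^\circ\wedge F_0^\circ)\wedge\omega_\delta^{n-2}\to\frac{4\pi^2}r\operatorname{disc}(E)\cdot\langle\omega^{n-2}\rangle. \tag{5.3}$$
Lemmas 5.1 and 5.2 and (5.3) prove assertion (4) on the fixed model.

### 5.2. Existence and the energy bound

Suppose first that $\mathcal F$ is stable. Take $\delta_j\to0$, and rescale $H_{\delta_j}$ by constants so that $\int_B\operatorname{tr}s_j\,dV=0$. The hypotheses of Proposition 4.2 follow from (5.1), Lemma 5.1, Proposition 3.2 and (3.3). So a subsequence converges to a tame HYM metric.

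Next suppose that $E$ is a direct sum of stable bundles on $Y$ of equal slope, and take $H_0$ block diagonal. Apply this construction to every summand, along a common sequence $\delta_j$. The direct sums $H_j$ converge to a tame HYM metric $H$, and
$$\int|i\Lambda_{\omega_{\delta_j}}F_{H_j}-\lambda|_{H_j}^2dV_{\delta_j}\to0.$$
The curvatures converge weakly in $L^2_{\rm loc}$. Lemma 5.2, (5.3) and lower semicontinuity show that $F_H\in L^2$ and that the inequality in (3) holds.

Now let $\mathcal F$ be polystable, and let $S_1,\dots,S_m\subset E$ be the corresponding saturated subsheaves. We reduce to the previous case.

Choose a model $Y'\to Y$ on which the $S_a$ become subbundles $S_a'\subset E'$. The determinant of $\bigoplus S'_a\to E'$ defines an effective divisor $Z$, and $Z\cdot\langle\omega^{n-1}\rangle=0$ because the slopes agree. By Lemma 2.3(a), $Z$ does not meet the part of $M$ over which $Y'\to Y$ is an isomorphism. Thus $\bigoplus S_a\to E$ is an isomorphism on $M$ outside codimension two. By reflexivity it is an isomorphism on $M$.

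After blowing up over $D$, we may therefore assume that the $S_a$, and the saturations $E_a$ of $S_1+\dots+S_a$, are subbundles on $Y$ itself. Put $G=\bigoplus E_a/E_{a-1}$. It has the same Chern classes as $E$. The two maps
$$E\longleftarrow\bigoplus S_a\longrightarrow G$$
have the same determinant, which vanishes on a divisor $Z$ of degree zero supported in $D$. This has two consequences.

- Under the resulting identification $E|_M=G|_M$, the logarithm of the ratio of smooth metrics on $E$ and $G$ is $O(\rho_Z)$. By Lemma 2.3(b), $E$ and $G$ have the same tame metrics.
- On higher models, the determinants of corresponding subbundles of $S_a$ and $E_a/E_{a-1}$ differ by a divisor supported over $Z$. Such a divisor has degree zero by Lemma 2.3(a). So $E_a/E_{a-1}$ is stable of slope $\mu(\mathcal F)$.

The previous case, applied to $G$, gives a tame HYM metric on $\mathcal F|_M$ satisfying (3) on the fixed model.

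### 5.3. The converse

Let $H=H_0e^s$ be tame, with $K_H=\lambda'$ constant. Let $M'\subset M$ be non-empty and Zariski open in $Y$. The results of §§2–3 apply to $M'$ as well. Let $S\subset E|_{M'}$ be a holomorphic subbundle, with orthogonal projections $\Pi$ for $H_0$ and $\Pi_H$ for $H$.

The function $v=\log(\det H|_S/\det H_0|_S)$ satisfies $|v|\le r|s|$, so $|v|$ is tame. Formula (3.2) for the two metrics gives
$$\Delta v=\operatorname{tr}(\Pi K_{H_0})-\lambda'\operatorname{rk}S-|\bar\partial\Pi|^2+|\bar\partial\Pi_H|_H^2 .$$
For $S=E$, Lemma 2.2 yields $\lambda'=\lambda$. In general, if one of the last two terms is integrable, then Lemma 2.2 applies to $v$ or to $-v$. It shows that the other term is integrable too, and that
$$d(\Pi)=-\int|\bar\partial\Pi_H|_H^2\,dV. \tag{5.4}$$

By (3.3) and (5.4), $\mathcal F$ is semistable, and every saturated subsheaf of slope $\mu(\mathcal F)$ is generically an $H$-parallel subbundle. Conversely, by (5.4) and Proposition 3.2, every non-zero parallel subbundle over such an $M'$ comes from a saturated subsheaf of slope $\mu(\mathcal F)$.

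Split $E$ generically into an orthogonal sum of as many non-zero parallel subbundles as possible. Each summand is stable, since otherwise it would split further. So $\mathcal F$ is polystable. This completes the proof of (1).

### 5.4. Uniqueness and other models

Let $H$ and $H'=He^s$ be tame HYM metrics. By §5.3, both have Einstein constant $\lambda$. The operator norm of $s$ is $\sup_{z\neq0}|\log(H'(z,z)/H(z,z))|$, so comparison with $H_0$ shows that $|s|_H$ is tame.

Use (4.1) with reference metric $H$ and $\Phi(x)=(1+x^2)^{1/2}$. It gives $\Delta\operatorname{tr}\Phi(s)=Q_\phi(s)\ge0$. By Lemma 2.2, $Q_\phi(s)=0$, and hence $\bar\partial s=0$. Being self-adjoint, $s$ is parallel. So the two connections agree.

If $\mathcal F$ is stable, §5.3 shows that there is no proper non-zero parallel subbundle, so $s$ is a constant scalar. This proves (2), and it extends (3) to every tame HYM metric.

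Finally, given any other model, shrink $M$ so that the model is an isomorphism over $M$, and blow up so that the complement of $M$ is a divisor. This preserves tameness, slopes and $\operatorname{disc}(E)\cdot\langle\omega^{n-2}\rangle$. Thus (3) and (4) hold on every model. ∎

## 6. Proof of Theorem B

Let $\theta$ be a smooth form in $\alpha$. Write $\theta_\varphi=\theta+dd^c\varphi$ and $V=V_\theta$. We use two standard facts.

- A big class contains a Kähler current with analytic singularities that is smooth exactly on the ample locus [Bo, Theorem 3.17].
- For a modification $p$, the non-Kähler locus of $p^*\alpha$ is the union of the exceptional locus and the preimage of the non-Kähler locus of $\alpha$ [To1].

### 6.1. Construction of the current

By [DT], $\theta_V$ has locally bounded coefficients on $\operatorname{Amp}(\alpha)$. There $\theta_V^n=1_{\{V=0\}}\theta^n$ has bounded density.

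Let $\psi_0\le V$ be the potential of a Kähler current as above. For small $b>0$, $\psi=(1+b)\psi_0$ is still the potential of a Kähler current. The function $w=\psi-V\le b\psi_0$ has compact superlevel sets in $\operatorname{Amp}(\alpha)$.

Choose a smooth convex $g:(-\infty,0]\to[0,1]$ with $0<g'\le1$, and put $\varphi_0=V+g(w)$. Then
$$\theta_{\varphi_0}=(1-g')\theta_V+g'\theta_\psi+g''\,i\partial w\wedge\bar\partial w$$
is locally bounded and locally uniformly positive. The forms on the right are bounded on each compact set $\{-k-1\le w\le-k\}$. So if $g'$ and $g''$ decay fast enough at $-\infty$, then $\theta_{\varphi_0}^n$ has bounded density.

We now smooth $\varphi_0$. It is $C^1$ and belongs to $W^{2,q}_{\rm loc}$ for all $q<\infty$. Take a locally finite partition of unity $(\tau_m)$ on $\operatorname{Amp}(\alpha)$, with compact supports in charts. Put $\varphi=\sum\tau_m\varphi_m$, where $\varphi_m$ is a mollification of $\varphi_0$ in the $m$-th chart.

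The difference $\theta_\varphi-\sum\tau_m\theta_{\varphi_m}$ involves only the functions $\varphi_m-\varphi_0$ and their first derivatives. Hence sufficiently fine mollifications give
$$\theta_\varphi>0,\qquad|\varphi-\varphi_0|\le1,\qquad\|\theta_\varphi^n-\theta_{\varphi_0}^n\|_{L^2}\le1 .$$
Since $|\varphi-V|\le2$, the function $\varphi$ extends to a $\theta$-psh function with minimal singularities. This proves (1).

### 6.2. Slopes

Let $\theta_\varphi$ be any current as in (1). Its pull-back to a model has minimal singularities. Therefore $\langle\omega^k\rangle$ is the positive product $\langle(p^*\alpha)^k\rangle$ [BEGZ, Definition 1.17].

Tosatti's orthogonality theorem [To2] says that $\langle\beta^{n-1}\rangle\cdot Z=0$ for every component $Z$ of the negative part of the divisorial Zariski decomposition of a big class $\beta$.

Let $Z$ be a prime divisor in the non-Kähler locus of $p^*\alpha$. For small $\varepsilon>0$, it lies in the negative part of $p^*\alpha-\varepsilon[\eta]$. Otherwise, Demailly's regularisation would give a Kähler current in $p^*\alpha$ with analytic singularities that is smooth at a general point of $Z$. Positive products are continuous on the big cone, so $Z\cdot\langle\omega^{n-1}\rangle=0$.

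This applies to all exceptional divisors and to all components of $D$. It follows that
$$\mu(\mathcal S)=c_1(\mathcal S)\cdot\langle\alpha^{n-1}\rangle/\operatorname{rk}\mathcal S .$$
By Lemma 2.3(b), it also follows that metrics of polynomial growth are tame. So (2) and (3) follow from Theorem A once we show that a tame HYM metric $H=H_0e^s$ has polynomial growth.

### 6.3. Polynomial growth

We use an auxiliary Monge–Ampère equation, in the spirit of [GPSS]. Work on $Y$, and pull back $\theta$ and $\varphi$. The density $\omega^n/\eta^n$ is still in $L^q$, because the Jacobian of $p$ is bounded.

Choose a compact set $L\subset M$ with $\int_{M\setminus L}\omega^n\le2^{-n}\int_M\omega^n$. By [BEGZ, Theorems 3.1, 4.1], every positive measure with $L^q$ density and total mass $\operatorname{vol}(\alpha)$ is the Monge–Ampère measure of a potential with minimal singularities. So there is such a potential $\varphi'$ with
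$$\langle\theta_{\varphi'}^n\rangle=a\,1_{M\setminus L}\,\omega^n,\qquad a\ge2^n .$$
The mixed Monge–Ampère inequality [Di] gives $\theta_{\varphi'}\wedge\omega^{n-1}\ge2\omega^n$ on $M\setminus L$. Thus $\varphi'-\varphi$ is bounded on $M$, and $\Delta(\varphi'-\varphi)\ge n$ on $M\setminus L$.

Since $M$ lies in the ample locus of $p^*\alpha$, there is a potential $\psi$ with $\theta_\psi\ge c\eta$ and $-C\rho\le\psi\le\varphi$. Then $\Delta(\psi-\varphi)\ge c\Lambda\eta-n$. By (4.3), the function $u=\operatorname{tr}(1+s^2)^{1/2}$ satisfies $\Delta u\ge-C(\Lambda\eta+1)$. Hence, for suitable constants $C_1,C_2>0$,
$$z=u+C_1(\psi-\varphi)+C_2(\varphi'-\varphi)$$
is subharmonic on $M\setminus L$.

Choose $k$ larger than the supremum of $z$ on a neighbourhood of $L$. The function $\max(z-k,0)$ is subharmonic and locally bounded on $M$, so it lies in $W^{1,2}_{\rm loc}$. It is at most $u+C$, so it is tame. By Lemma 2.2 it is harmonic. It is non-negative and vanishes near $L$, so it vanishes identically.

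Therefore $|s|\le u\le C+C_1(\varphi-\psi)\le C'\rho$, which is polynomial growth. ∎
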